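# Linking numbers and the Weinstein conjecture for arbitrary flows

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

This paper shows that the three-dimensional Weinstein conjecture is a special case of a statement about linking numbers, which needs neither a contact form nor an invariant volume.

Throughout, $Y$ is a closed connected oriented 3-manifold with $H^1(Y;\mathbb R)=0$, and $X$ is a smooth vector field on $Y$ without zeros, with flow $\varphi_t$. An *invariant measure* is a finite signed Borel measure $\mu$ preserved by the flow. It defines a closed 1-current $\theta\mapsto\int\theta(X)\,d\mu$. If $X$ has no closed orbit, any two invariant measures have a linking number $\operatorname{lk}(\sigma,\mu)$, given by the Gauss integral (see [A], [G] and Section 2).

**Conjecture 1.1** (Weinstein [W]). *The Reeb vector field of any contact form on $Y$ has a closed orbit.*

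This is now a theorem of Taubes [T1]. The contact condition has a simple meaning in terms of linking: the contact volume links every invariant probability measure exactly once. Our main result says that this property alone forces a closed orbit. The measure that does the linking may be singular and may change sign, and the flow may be dissipative.

**Theorem 1.2.** *If $X$ has no closed orbit, then it has an invariant probability measure $\mu$ such that $\operatorname{lk}(\sigma,\mu)=0$ for every invariant measure $\sigma$.*

Call $X$ *geodesible* if there is a 1-form $\alpha$ with $\alpha(X)=1$ and $i_Xd\alpha=0$. Equivalently, its orbits are unit speed geodesics of some Riemannian metric. Following Ghys [G], call $X$ *right-handed* if the linking form is positive on all pairs of invariant probability measures.

**Corollary 1.3.**

1. *Every geodesible vector field on $Y$ has a closed orbit. In particular, every oriented foliation of a Riemannian 3-sphere by geodesics has a closed leaf.*
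2. *Every right-handed vector field on $Y$ has a closed orbit.*
3. *If $X$ is uniquely ergodic and has no closed orbit, then its invariant measure has self-linking number zero.*

**Proof:** Parts (2) and (3) are immediate. For (1), fix a volume form $\mathrm{vol}$ and write $d\alpha=f\,i_X\mathrm{vol}$. This form is closed, so $\sigma=f\,\mathrm{vol}$ is an invariant measure. If $X$ had no closed orbit, we would have $\operatorname{lk}(\sigma,\mu)=\int\alpha(X)\,d\mu=1$ for every invariant probability measure $\mu$, contrary to Theorem 1.2. ∎

Hofer [H] proved Conjecture 1.1 for $S^3$ and for overtwisted structures. Chen [Ch] used Taubes' Seiberg–Witten theory to treat hypersurfaces of contact type in certain symplectic 4-manifolds. After [T1], Hutchings and Taubes [HT] found closed orbits for stable Hamiltonian structures, and Rechtman [R] found them for geodesible fields that are real analytic or preserve a volume. Both results hold on all closed oriented 3-manifolds other than torus bundles. For volume-preserving fields, part (2) of the corollary follows from Prasad [P], and part (3) is due to Taubes [T2]. To my knowledge, none of the three parts was known for general smooth fields, even on $S^3$. Some hypothesis is necessary, since K. Kuperberg [K] constructed smooth flows on $S^3$ without closed orbits. Theorem 1.2 constrains every such example.

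Besides monopole Floer homology [KM], the proof uses the following result from embedded contact homology.

**Theorem 1.4** ([Hu], [CH], [CHR]). *For each positive contact structure on $Y$ there are functions $c_k$, $k\ge1$, on the set of its contact forms, with these properties.*

1. *$c_k(\alpha)$ is a finite sum of periods of closed Reeb orbits of $\alpha$.*
2. *$(\min f)\,c_k(\alpha)\le c_k(f\alpha)\le(\max f)\,c_k(\alpha)$ for every function $f>0$.*
3. *$c_k(\alpha)^2/k\to2\int_Y\alpha\wedge d\alpha$ as $k\to\infty$.*

The idea of the proof is to approximate invariant measures by smooth closed 2-forms, and to find closed characteristics of these forms whose length stays bounded. The difficulty is that the linking number of two nearby curves is unbounded. We avoid it by letting the approximations deviate from $X$ in only one coordinate at a time, a device suggested by Le Calvez's decomposition of surface maps into twist maps [LC]. Where $X$ is not recurrent, the approximations have to differ substantially from $X$, and this creates spurious closed orbits. These are excluded homologically, near an innermost chain recurrent set.

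The analysis in Step 1 follows Taubes [T1], combined with Struwe's monotonicity argument [St]. The cone fields of Step 2 follow Sullivan [Su]. Step 3 plays Theorem 1.4(1) against Theorem 1.4(3), as in [CH] and [I].

We close with two remarks. First, the hypothesis on $H^1(Y;\mathbb R)$, which is the one in Weinstein's original conjecture, cannot simply be dropped: an irrational linear flow on $T^3$ is geodesible. We do not treat the case $b_1(Y)>0$. Second, the measure in Theorem 1.2 can be smooth, as for horocycle flows on Seifert fibered homology spheres.

## 2. The proof

We first collect some facts about linking. Constants $C$ may change from line to line.

On the oriented blow-up of $Y\times Y$ along the diagonal there is a smooth 2-form $G$ such that $\operatorname{lk}(\gamma,\gamma')=\int_{\gamma\times\gamma'}G$ for disjoint closed curves [BC]. The form $dG$ is a sum of forms pulled back from the two factors. We may assume that the pairing defined by $G$ is symmetric. Write $\int_{\tau\times b}G$ for the pairing of an invariant measure $\tau$ with an arc $b$, and set $\operatorname{lk}(\tau,\mu)=\int_{\tau\times\mu}G$.

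**Lemma 2.1.** *In a fixed chart, $\int_{a\times b}|G|\le C$ for all disjoint straight segments $a,b$.*

**Proof:** The form $G$ is smooth in the variables $p$, $q$ and $n=(p-q)/|p-q|$. As $p$ or $q$ runs along a segment, $n$ traces an arc of length at most $\pi$. The map $n:a\times b\to S^2$ is injective or has rank at most one. So the lift of $a\times b$ to the blow-up has bounded area. ∎

Let $G_\eta$ be $G$ multiplied by a cutoff that vanishes near the diagonal and equals 1 at distance $\ge\eta$ from it. Let $N_\eta(b)$ be the set of points whose orbit comes within $\eta$ of $b$ in a time of absolute value at most 1. Orbits are straight in a flow box. So for a straight segment $b$ in a flow box, Lemma 2.1 gives
$$\int_{|\tau|\times b}|G-G_\eta|\le C\,|\tau|(N_\eta(b)).\tag{1}$$

**Lemma 2.2.** *Let $R$ be a compact invariant set containing no closed orbit, let $\rho=\operatorname{dist}(\cdot,R)$, and let $\tau$ be an invariant measure on $R$.*

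1. *For every invariant measure $\mu$, the integral $\operatorname{lk}(\tau,\mu)$ converges and is at most $C\|\tau\|\|\mu\|$ in absolute value. It is weakly continuous in $\mu$ on bounded sets.*
2. *$\nu_\tau=\int_\tau G$ is a smooth closed 1-form on $Y\setminus R$. Its periods are the linking numbers with $\tau$, and $|\nu_\tau|=o(1/\rho)$ near $R$.*
3. *Let $U$ be a compact forward invariant set such that $\operatorname{lk}(\tau,\mu)>0$ for all invariant probability measures $\mu$ on $U$. For large $T$, the form $\nu=\frac1T\int_0^T\varphi_t^*\nu_\tau\,dt$ also has the properties in (2), and $\nu(X)$ extends to a continuous positive function on $U$.*

**Proof:** In a flow box, $\tau$ is the product of $dz$ with a transverse measure. This has no atoms, because $\tau$ is finite and $R$ contains no closed orbit. So the right side of (1) tends to zero uniformly over orbit segments $b$ of bounded length. Hence $\int_{\tau\times b}G$ is continuous in $b$. Its integral against $\mu$, for $b=\varphi_{[0,T]}(y)$, is $T\operatorname{lk}(\tau,\mu)$. This proves (1).

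For (2), integrate the bound $|G|\le C\operatorname{dist}^{-2}$ first along orbits, and use again that there are no atoms.

For (3), $\nu(X)(y)$ is $\frac1T\int_{\tau\times b}G$ with $b=\varphi_{[0,T]}(y)$. If this were nonpositive somewhere in $U$ for arbitrarily large $T$, the corresponding segments would accumulate on an invariant probability measure with $\operatorname{lk}(\tau,\mu)\le0$. ∎

The same averaging proves a standard fact [Sc]: a smooth 1-form with positive integral against all invariant probability measures of a flow differs by an exact form from one that is positive on the vector field. A partition of unity gives this in families.

A *Hamiltonian structure* is a nowhere zero closed 2-form $\omega$ on $Y$. We orient its characteristics so that a 1-form $\theta$ is positive on them when $\theta\wedge\omega>0$. We regard closed 2-forms as 1-currents. Thus if $\omega=d\nu$, then $\operatorname{lk}(\omega,\Gamma)=\int_\Gamma\nu$, and we put $h(\omega)=\operatorname{lk}(\omega,\omega)=\int\nu\wedge\omega$. An *orbit set* is a finite sum of closed characteristics with positive integer coefficients. A piecewise smooth path $\omega_s$ of Hamiltonian structures is *increasing* if $\dot\omega_s=d\theta_s$ with $\theta_s\wedge\omega_s>0$. We write $\omega\prec\omega'$ if an increasing path leads from $\omega$ to $\omega'$.

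We also need the following compactness theorem.

**Lemma 2.3** ([PPS, Theorem 1.2(i)]). *Let $(u_\varepsilon,\nabla_\varepsilon)$ be sections and unitary connections of a Hermitian line bundle over a closed oriented Riemannian $n$-manifold, with $|u_\varepsilon|\le1$. Let $F_\varepsilon$ be the real 2-form $i\nabla_\varepsilon^2$. Suppose that*
$$\int|\nabla_\varepsilon u_\varepsilon|^2+\varepsilon^2|F_\varepsilon|^2+\varepsilon^{-2}(1-|u_\varepsilon|^2)^2$$
*stays bounded as $\varepsilon\to0$. Then along a subsequence $F_\varepsilon+d\langle\nabla_\varepsilon u_\varepsilon,iu_\varepsilon\rangle$ converges, as a current, to $2\pi$ times an integral $(n-2)$-cycle.*

**The Proof of Theorem 1.2:**

There are four steps.

**Step 1: Closed characteristics with uniform bounds.** This step does not involve $X$. The point of the next proposition is that $B$ does not depend on the path.

**Proposition 2.4.** *Let $\omega_-\prec\omega_+$ and $h(\omega_-)>0$. There is a constant $B$ with the following property. If $\omega_s$, $s\in[0,1]$, is a smooth increasing path with $\omega_-\prec\omega_0$ and $\omega_1\prec\omega_+$, then for some $s$ there is an orbit set $\Gamma$ of $\omega_s$ with*
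$$\operatorname{lk}(\dot\omega_s,\Gamma)\le B,\qquad\operatorname{lk}(\omega_s,\Gamma)\ge1 .$$

Given $\omega=d\nu$, choose a metric $g$ for which $m=*\omega$ has unit length. The spinor bundle splits into the $\pm1$ eigenbundles of $i\operatorname{cl}(m)$, and we write $\psi=(\psi_+,\psi_-)$ accordingly. We use the spin$^c$ structure for which the $+1$ eigenbundle is trivial. We write spin$^c$ connections as $A_0+ia$, where $A_0$ is flat on the determinant line. For $r\ge1$ put
$$\mathcal L(a,\psi)=\tfrac12\mathrm{cs}(a)-r\int a\wedge\omega+r\int\langle D_a\psi,\psi\rangle,\qquad\mathrm{cs}(a)=\int a\wedge da .$$
This is the Chern–Simons–Dirac functional of [KM] with an exact perturbation, after rescaling the spinor. Define $q(\psi)$ by $\langle q(\psi),\theta\rangle=\langle i\operatorname{cl}(\theta)\psi,\psi\rangle$. The critical points solve
$$*da=r\,(m-q(\psi)),\qquad D_a\psi=0.\tag{2}$$
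Up to gauge there is one reducible solution, $(r\nu,0)$. In Lemmas 2.5 and 2.6, $(g,\omega)$ ranges over a compact smooth family, $r$ is large, and the constants depend only on the family.

**Lemma 2.5.** *There is a nondegenerate irreducible solution $\mathfrak c_0=(a_0,\psi_0)$, depending smoothly on the data, with $|da_0|\le C\sqrt r$. For any solution $\mathfrak c=(a,\psi)$ put $f=da-da_0$. There is a number $\ell=\ell(\mathfrak c)\ge0$ with these properties.*

1. *$\|f\|_\infty\le Cr$ and $\|f\|_1\le C\ell$.*
2. *$*f=\kappa m+f'$, where $\kappa\ge0$, $\int\kappa\ge\ell/C$, and $\|f'\|_1=o(1)\,\ell$ as $r\to\infty$.*
3. *The contribution of the metric to the derivative of $\mathcal L(\mathfrak c)-\mathcal L(\mathfrak c_0)$ along the family is at most $C\sqrt r\,\ell$ in absolute value.*
4. *If $r\to\infty$, the data converge and $\ell$ stays bounded, then along a subsequence $f\to2\pi\Gamma$ for an orbit set $\Gamma$ of the limiting structure.*

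**Proof:** Rescale the metric by $r$. Then (2) holds with $r=1$, and near each point $(g,m)$ is within $O(r^{-1/2})$ of $(\mathbb R^3,dz)$. The Weitzenböck formula gives
$$\nabla^*\nabla\psi=\big(i\operatorname{cl}(m)-|\psi|^2-\tfrac14\mathrm{scal}\big)\psi.\tag{3}$$
By the maximum principle $|\psi|^2\le1+C/r$. So all solutions satisfy local $C^k$ bounds modulo gauge.

Consider a limit on $\mathbb R^3$. By (3), $\Delta|\psi_-|^2\ge2|\psi_-|^2$, and since $\psi_-$ is bounded it vanishes. Hence
$$*da=(1-|\psi_+|^2)\,dz,\qquad|\psi_+|\le1 .$$
If $|\psi_+|=1$ somewhere, the strong maximum principle shows that the limit is gauge equivalent to the *vacuum* $a=0$, $\psi=(1,0)$.

Linearize at the vacuum, in the gauge where $\psi_+$ is real. By (3), the variation $v$ of $\psi$ satisfies $\Delta v=2v$, so it vanishes if it is bounded. The linearized Dirac equation then forces the variation of $a$ to vanish. Thus every bounded solution of the linearized equations is pure gauge. It follows that the extended (gauge-fixed) Hessian at the vacuum, a constant coefficient elliptic operator, is invertible.

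Take a unit section $\psi_+$, put $\psi_-=0$, and take the connection for which $\psi_+$ is parallel in its eigenbundle. This solves (2) up to $O(r^{-1/2})$. Patching the local inverses inverts its extended Hessian uniformly. The implicit function theorem gives $\mathfrak c_0$, within $O(r^{-1/2})$ of this configuration.

Let $D(y)$ be the $C^1$ distance, modulo gauge, between $\mathfrak c$ and $\mathfrak c_0$ on the unit ball about $y$. It is uniformly bounded. We claim there are $\varepsilon_0,\rho_0>0$ such that
$$D(y)\le\tfrac12\sup_{B(y,\rho_0-2)}D\qquad\text{whenever }|\psi_+|\ge1-\varepsilon_0\text{ on }B(y,\rho_0).$$
Otherwise take counterexamples with $\varepsilon_0\to0$ and $\rho_0,r\to\infty$. Both solutions converge to the vacuum. Their difference in the gauge $\psi_+>0$, divided by $D(y)$, converges by elliptic estimates to a nonzero bounded solution of the linearized equations. We have just excluded this.

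Let $Z=\{|\psi_+|<1-\varepsilon_0\}$, let $n$ be the largest number of disjoint unit balls centered in $Z$, and put $\ell=n/\sqrt r$. Iterating the claim gives $D\le Ce^{-\operatorname{dist}(\cdot,Z)/C}$, with $D=0$ if $Z$ is empty. Balls have polynomial volume growth, so $\int D\le Cn$. Scaling back gives (1). It also gives (3), because the derivative in question is the integral of a local gauge invariant expression in $\psi$ and $\nabla\psi$.

On the $\rho_1$-neighborhood of $Z$, for fixed $\rho_1$, the description of the limits gives $*f=(1-|\psi_+|^2)_+\,m+o(1)$. This neighborhood has volume at most $C\rho_1^3n$. Outside it, $\int|f|\le Ce^{-\rho_1/C}n$. Each of the $n$ balls contributes a definite amount to $\int(1-|\psi_+|^2)_+$. Letting $\rho_1\to\infty$ slowly proves (2).

For (4), return to the original metric. Apply Lemma 2.3 with $\varepsilon=r^{-1/2}$, $u=\psi_+/(1+C/r)$, and the induced connection. The energy is at most $C(1+\ell)$. For $\mathfrak c_0$ the resulting currents tend to zero, since $|u|\to1$ uniformly and $\nabla u$ is bounded. The 1-forms $\langle\nabla u,iu\rangle$ for $\mathfrak c$ and $\mathfrak c_0$ differ by $O(\ell/\sqrt r)$ in $L^1$. Hence $f\to2\pi\Gamma$ for an integral 1-cycle $\Gamma$. By (2), $\Gamma$ is positively tangent to the characteristics. An integral 1-cycle is a sum of Lipschitz loops, so $\Gamma$ is an orbit set. ∎

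Put $\Delta\mathrm{cs}=\mathrm{cs}(\mathfrak c)-\mathrm{cs}(\mathfrak c_0)$ and
$$\mathcal A(\mathfrak c)=\frac{\mathcal L(\mathfrak c_0)-\mathcal L(\mathfrak c)}r=\int\nu\wedge f-\frac{\Delta\mathrm{cs}}{2r}.\tag{4}$$
Differentiate with the configuration $\mathfrak c$ held fixed. Then $\partial_r\mathcal A=\Delta\mathrm{cs}/2r^2$. Along an increasing path, with any smooth choice of metrics, Lemma 2.5 gives for large $r$
$$\partial_s\mathcal A=\int\theta_s\wedge f+O(\ell/\sqrt r)\ge\ell/C.\tag{5}$$

Let $\widehat C$ be the Floer complex of [KM], over $\mathbb Z/2$, for a small generic perturbation of $\mathcal L$. Grade it so that $\mathfrak c_0$ has degree $0$. Its generators are the irreducible critical points and a tower of boundary-unstable reducibles, which descends in degree. Call a solution of (2) *$k$-critical* if it is a limit of generators of degree $-k$ as the perturbations tend to zero and the data converge. Call it *strictly* $k$-critical if these generators can be taken irreducible.

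**Lemma 2.6.** *Let $k\ge0$.*

1. *Every solution satisfies $|\Delta\mathrm{cs}|\le C(r^{2/3}\ell^{4/3}+r^{1/2}\ell)$.*
2. *If $h(\omega)>0$ on the family, every $k$-critical point satisfies $\Delta\mathrm{cs}\ge-Cr^{7/8}\ell$, with constants independent of $k$.*
3. *If $r$ is large depending on $k$, every $k$-critical point satisfies $\Delta\mathrm{cs}\le Cr^{7/8}\ell$.*

**Proof:** Let $b$ be the coclosed primitive of $f$. Split the Green's function integral at radius $(\ell/r)^{1/3}$. Lemma 2.5(1) gives $|b|\le Cr^{2/3}\ell^{1/3}$. The coclosed primitive of $da_0$ is $O(\sqrt r)$. This proves (1).

Next we show that the spectral flow of the extended Hessian from $\mathfrak c_0$ to $\mathfrak c$ is $\Delta\mathrm{cs}/4\pi^2+O(r^{3/2})$. In the rescaled metric all the operators involved have bounded geometry, and $Y$ has volume $O(r^{3/2})$. So they have $O(r^{3/2})$ eigenvalues in any fixed interval. Therefore deleting the bounded zeroth order terms that contain $\psi$ changes the spectral flow by $O(r^{3/2})$.

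For the Dirac operators that remain, the spectral flow is $\Delta\mathrm{cs}/4\pi^2$ plus eta invariants and kernel dimensions [APS]. The eta invariant is
$$\pi^{-1/2}\int_0^\infty t^{-1/2}\operatorname{Tr}(De^{-tD^2})\,dt .$$
The part $t\le1$ is $O(r^{3/2})$, because the pointwise trace is $O(t^{1/2})$ by [BF], with a constant controlled by the local geometry. The part $t\ge1$ is bounded by $C\operatorname{Tr}e^{-D^2}=O(r^{3/2})$.

The degree of an irreducible generator is minus this spectral flow. The degree of a boundary-unstable generator is at most minus the spectral flow, up to a constant. Kernels have dimension $O(r^{3/2})$. So
$$\Delta\mathrm{cs}\le4\pi^2k+Cr^{3/2}\ \text{ at $k$-critical points},\qquad\Delta\mathrm{cs}\ge4\pi^2k-Cr^{3/2}\ \text{ at strictly $k$-critical points}.\tag{6}$$
At the reducible, $\Delta\mathrm{cs}=r^2h(\omega)-O(r)$, which is positive if $h(\omega)>0$. Now (2) and (3) follow from (1) when $\ell\le r^{5/8}$, and from (6) when $\ell\ge r^{5/8}$. ∎

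Since $Y$ is a rational homology sphere, the homology of $\widehat C$ is $\mathbb Z/2$ in every other sufficiently negative degree [KM]. For such a degree $-k$, let $w_k(g,\omega,r)$ be the maximum, over cycles representing the nonzero class, of the least value of $\mathcal A$ on a generator in the cycle. Continuation maps and the energy identity show, as in [T1], that this number converges as the perturbation tends to zero, and that the limit is continuous in $(g,\omega,r)$. We denote the limit by $w_k$ as well. It is the value of $\mathcal A$ at a $k$-critical point.

**Lemma 2.7.** *Along a smooth path of data with parameter $u$, each right Dini derivative of $w_k$ equals $\partial_u\mathcal A(\mathfrak c)$ for some $k$-critical point $\mathfrak c$ with $\mathcal A(\mathfrak c)=w_k$.*

**Proof:** Let $u_n\downarrow u$, and let $\mathfrak c_n$ be $k$-critical points realizing $w_k(u_n)$. A subsequence converges to a $k$-critical point $\mathfrak c$ realizing $w_k(u)$. On the Coulomb slice, $\mathcal L_u$ is a polynomial with Fredholm Hessian. The Łojasiewicz–Simon inequality [Si] therefore gives
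$$|\mathcal L_u(\mathfrak c_n)-\mathcal L_u(\mathfrak c)|\le C\|\nabla\mathcal L_u(\mathfrak c_n)\|^p$$
for some $p>1$. The gradient on the right is $O(u_n-u)$, so the left side is $o(u_n-u)$. Hence the difference quotients of $w_k$ converge to $\partial_u\mathcal A(\mathfrak c)$. ∎

**Proof of Proposition 2.4:** Fix metrics $g_\pm$ for $\omega_\pm$. Fix a short increasing path ending at $\omega_-$, with $h>0$ along it, and one starting at $\omega_+$. Paths of the form $\omega+s\,dm$ will do. Fix metrics along both.

*Lower bound.* Take $r_1$ large. By (6), for large $k$ there is no strictly $k$-critical point at $r=r_1$. So at the start of the first path, $w_k$ is the value at the reducible, namely $r_1h/2-O(\sqrt{r_1})\ge4\pi$. Fix such a $k$.

Given $r>r_1$, run along this path while the parameter increases from $r_1$ to $r$, with $s$ an affine function of the parameter to the power $-1/8$. At parameter value $r'$, the rate of change of $s$ is at least $C^{-1}r_1^{1/8}r'^{-9/8}$. By (5) and Lemma 2.6(2), $\mathcal A$ has nonnegative derivative at every $k$-critical point, provided $r_1$ was large enough. By Lemma 2.7, $w_k(g_-,\omega_-,r)\ge4\pi$ for all $r>r_1$.

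*Upper bound.* Run backwards along the second path while the parameter increases from a large $r_2$ to $r$, and use Lemma 2.6(3). The same argument shows that $w_k(g_+,\omega_+,r)\le B$ for all $r>r_2$, where $B$ is the value of $w_k$ at the far end of that path at $r_2$.

Now let $\omega_s$ be as in the statement. Extend it to an increasing path from $\omega_-$ to $\omega_+$, with metrics interpolating between $g_-$ and $g_+$. For large $r$, (5) and Lemma 2.7 show that $w_k$ is nondecreasing along this path. So it takes values in $[4\pi,B]$. At some $s_r\in[0,1)$ its lower right Dini derivative is at most $B$. Thus there is a solution with $\mathcal A\ge4\pi$ and $\partial_s\mathcal A\le B$.

By (5), $\ell$ is bounded as $r\to\infty$, and so $\Delta\mathrm{cs}=O(r^{2/3})$ by Lemma 2.6(1). Pass to a subsequence with $s_r\to s$ and $f\to2\pi\Gamma$. Then (4) and (5) give $2\pi\operatorname{lk}(\omega_s,\Gamma)\ge4\pi$ and $2\pi\operatorname{lk}(\dot\omega_s,\Gamma)\le B$. ∎

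**Step 2: Approximating invariant measures.** Recall that $y$ is *chain recurrent* if, for all $\varepsilon$ and $L$, there is a closed chain through $y$ of orbit segments of length at least $L$, with jumps smaller than $\varepsilon$. In Steps 2 and 3, $R$ is a nonempty compact connected invariant set of chain recurrent points that contains no closed orbit, and $\rho=\operatorname{dist}(\cdot,R)$. We allow $R=Y$, and we allow closed orbits outside $R$. We are given finitely many positive invariant measures on $R$, and $\sigma$ is a linear combination of them.

Choose finitely many disjoint flow boxes $D^2\times[0,z_0]$, called *gates*, with coordinates $(x_1,x_2,z)$ and $X=\partial_z$. Choose them so that for some $L$, every orbit segment of length $L$ crosses the core $\frac12D^2\times[0,z_0]$ of some gate. A finite measure without atoms on a disc charges only countably many lines. So after rotating the coordinates we may assume:

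$$\text{the given measures vanish on every plane }x_1=\text{const and }x_2=\text{const}.\tag{7}$$

Let $e$ be the vector field, supported in the interiors of the gates, that equals $\beta(x)\beta_1(z)\partial_{x_1}+\beta(x)\beta_2(z)\partial_{x_2}$ in each gate. Here $\beta$ is a bump function equal to 1 on $\frac34D^2$, and $\beta_1,\beta_2$ are nonzero bump functions supported in the lower and upper halves of $[0,z_0]$.

Consider curves tangent to $X+ue$, where $u$ is a real-valued control. Such a curve has $x_2$ constant in the lower half of a gate and $x_1$ constant in the upper half. On the other hand, one crossing of a core can move the curve to any nearby orbit, with a control proportional to the displacement. In particular there is $K\ge1$ with the following property. If $\rho(y)$ is small, then $y$ can be joined to $R$, and $R$ to $y$, by such an arc along which $|u|\le K\rho(y)$ and $\rho\le K\rho(y)$.

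Let $U$ be $Y$, or a compact forward invariant neighborhood of $R$ with boundary transverse to $X$. Assume that $\operatorname{lk}(\sigma,\mu)>0$ for all invariant probability measures on $U$. Let $\nu$ be the form given by Lemma 2.2(3) for $\sigma$, with $\nu(X)\ge2c>0$ on $U$.

For $\delta>0$, call $X+ue$ *narrow* at $y$ if $|u|\le3K\rho(y)+\delta$. Since $|\nu|=o(1/\rho)$, we can fix a small $\rho_0$ such that $\nu\ge c$ on narrow vectors wherever $\delta\le\rho\le3K\rho_0$. We always take $\delta$ much smaller than $\rho_0$. Define a field of convex cones by
$$\mathcal K_\delta(y)=\begin{cases}\text{the nonnegative multiples of narrow vectors},&\rho(y)\le\rho_0,\\ \{v:|v|\le M\nu(v)\},&\rho(y)>\rho_0 .\end{cases}$$
The constant $M$ is so large that the second cone contains in its interior both $X$ and, where $\rho\le3K\rho_0$, all narrow vectors. The value $M=\infty$ stands for the half-space $\nu\ge0$.

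A Lipschitz curve is *admissible* if it is tangent to $\mathcal K_\delta$. A piecewise smooth curve is *strict* if locally one of two things holds. Either it lies in $\{\rho<3K\rho_0\}$ and is tangent to narrow vectors with strict inequality, or it lies in $\{\rho>\rho_0\}$ and is tangent to the interior of the cone. Strict curves are admissible. A strict arc extends to a family of strict arcs through all nearby points, by using the same control. A *barrier* is an open set $A\ne\emptyset,Y$ with $\bar A\subset U$ that no strict curve can leave.

**Lemma 2.8.** *If $A$ is a barrier, then $\rho\ge2\rho_0$ on $\partial A$. If $M=\infty$, there is no barrier.*

**Proof:** Using the gates, a strict curve can follow any chain of long orbit segments with small enough jumps. So if $y\in R\cap\bar A$, then $y$ can be reached from a point of $A$ near $y$, and hence $y\in A$. Thus $\partial A$ misses $R$.

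Let $y\in\partial A$ minimize $\rho$, and suppose $\rho(y)<2\rho_0$. The connected set $V=\{\rho<\rho(y)\}$ lies in $A$ or in the exterior of $A$. Take the arcs joining $y$ to $R$ and $R$ to $y$, and keep the parts adjacent to $y$ on which $\rho\ge\rho(y)/2$. These are strict, and they lead from $y$ into $V$ and from $V$ to $y$. If $V\subset A$, the second arc gives $y\in A$. If $V$ is exterior, an arc near the first one leaves $A$. Both are impossible.

Now let $M=\infty$. Near a point of $\partial A$, write $\nu=df$. Strict arcs can go from a point to any nearby point where $f$ is larger, so $A$ is locally of the form $\{f>\text{const}\}$. Push $\partial A$ forward for time $t$ along $X/\nu(X)$. For small $t$, the result bounds a smaller barrier $A_t$. By the first assertion $\rho\ge2\rho_0$ on $\partial A_t$, so we can continue for all $t\ge0$. The form $\nu$ is bounded on $\{\rho\ge\rho_0\}$. Hence the nested surfaces $\partial A_1,\partial A_2,\dots$ are a definite distance apart, which is impossible in a compact manifold. ∎

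For the rest of Steps 2 and 3, take $U=Y$. A *mixture* is a current $\int\gamma_p\,d\lambda(p)$, where the $\gamma_p$ are closed curves and $\lambda$ is a finite positive measure.

**Lemma 2.9.** *There is a finite $M$ such that the following hold for all small $\delta$.*

1. *Any two points are joined by a strict arc of length at most $C(\delta)$, and there is a Hamiltonian structure with characteristics tangent to $\mathcal K_\delta$.*
2. *Each positive invariant measure $\tau$ on $R$ is a limit of smooth closed 2-forms $\tau^j$. These are mixtures of closed curves tangent to $X+ue$, with $|u|\le\delta_j$ and $\rho\le\delta_j$ along them, for any prescribed sequence $\delta_j\to0$.*

**Proof:** First we thicken curves. Let $\gamma$ be a closed strict curve containing two disjoint orbit segments of length $L$. A small displacement at any point of $\gamma$ can be propagated around $\gamma$, and then cancelled by a control in one of the two segments. The same mechanism lets us round corners. So we obtain a smooth family $\gamma_p$ of closed strict curves, with $p$ in a small ball, for which $(p,t)\mapsto\gamma_p(t)$ is a submersion. Average the $\gamma_p$ against a bump function in $p$. The result is a smooth closed 2-form that is nonzero along $\gamma_0$. Its direction lies in the cones, since they are convex.

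The interior of the set reached from a point by strict curves is nonempty and cannot be left. So if there is no barrier, it is all of $Y$. Then any two points can be joined, with bounded length by compactness, and every point lies on a curve $\gamma$ as above. A finite sum of thickenings is a Hamiltonian structure.

Apply this with $M=\infty$ and one value of $\delta$, using Lemma 2.8. We get a Hamiltonian structure whose characteristic field $W$ has $\nu(W)>0$ on $\{\rho\ge2\rho_0\}$. Choose $M$ so that $W$ lies in the interior of the cones there. If $A$ were a barrier for this $M$ and some $\delta$, then $\partial A\subset\{\rho\ge2\rho_0\}$, and the flow of $W$ would carry $\bar A$ into $A$. But $W$ preserves a volume. This proves (1).

For (2), it suffices to treat ergodic $\tau$. Take a long segment of a generic orbit that nearly closes up. Close it with a small control in one gate, thicken it, and divide by its duration. ∎

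Fix this $M$. Write $|\Gamma|$ for the length of $\Gamma$. Near each point, some function increases along all the cones. So closed admissible curves have length bounded below, uniformly in $\delta$. We extend the notation $\tau^j$ linearly to combinations of the given measures.

**Lemma 2.10.** *Let $\tau$ be a combination of the given measures, and let $\varepsilon>0$. There are $c'>0$ and $\delta_0>0$, independent of $\varepsilon$, and an index $j_0$, such that for all $i,j\ge j_0$ and all closed curves $\Gamma$ admissible for $\delta_0$,*
$$|\operatorname{lk}(\tau^i-\tau^j,\Gamma)|\le\varepsilon|\Gamma|,\qquad\operatorname{lk}(\sigma^j,\Gamma)\ge c'|\Gamma| .$$
*Moreover $\operatorname{lk}(\tau^j,\tau^j)\to\operatorname{lk}(\tau,\tau)$.*

**Proof:** Fix $\rho_1\ll\rho_0$ and $\delta_0\le\rho_1$. Suppose that $\Gamma$ comes within $\rho_1$ of $R$ while inside a gate. By Gronwall's inequality it is narrow, with control $O(\rho_1)$, during its whole passage through the gate. Replace this passage by two straight segments, one in each half of the gate, keeping the points at heights $0$, $z_0/2$ and $z_0$. Let $\Gamma^\circ$ be the result of all these replacements. Treat the curves $\gamma$ that make up $\tau^j$ in the same way.

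Each replacement is a homotopy inside a plane $x_2=\text{const}$ in the lower half, and inside a plane $x_1=\text{const}$ in the upper half. For almost every $\gamma$, these planes differ from the ones used by $\Gamma$. The other parts of $\Gamma$ in the gates stay at distance $\ge\rho_1$ from $R$, while the homotopy of $\gamma$ stays within $o(1)$ of $R$. So for large $j$ the curves never cross, and
$$\operatorname{lk}(\gamma,\Gamma)=\operatorname{lk}(\gamma^\circ,\Gamma^\circ).$$

The mixtures of the $\gamma^\circ$ still converge to $\tau$. Near $R$, the curve $\Gamma^\circ$ consists of at most $C|\Gamma|$ straight segments $b$ in flow boxes. Each is an orbit segment or lies in one of the planes above. These segments form a compact family, so (7) gives
$$\sup_b|\tau|(N_{2\eta}(b))\to0\quad\text{as }\eta\to0,$$
where $|\tau|$ may be replaced by the sum of the given measures. The curves $\gamma^\circ$ are polygons, and each of their edges is close to an orbit segment. So Lemma 2.1 gives the estimate (1) for their mixtures, in the limit $j\to\infty$, with $N_{2\eta}$ in place of $N_\eta$. For fixed $\eta$ the kernel $G_\eta$ is smooth. We conclude that
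$$\operatorname{lk}(\tau^j,\Gamma)=\int_{\tau\times\Gamma^\circ}G+o(1)\,|\Gamma|\qquad(j\to\infty),\tag{8}$$
uniformly in $\Gamma$. We also see that $\int_{\tau\times b}G$ is the uniform limit of $\int_{\tau\times b}G_\eta$, and so is continuous in $b$. The first inequality follows from (8). The last assertion follows by averaging (8) over the curves $\Gamma$ that make up $\tau^j$.

For the second inequality, note that $\nu=\nu_\sigma+dp$, where
$$p(y)=\frac1T\int_0^T\Big(\int_{\sigma\times\varphi_{[0,t]}(y)}G\Big)dt$$
is continuous on $Y$. So $\int_{\sigma\times\Gamma^\circ}G$ is the sum of the integrals of $\nu$ over the pieces of $\Gamma^\circ$, and on straight segments these integrals are continuous in the segment. There are three kinds of pieces.

- On orbit segments, $\nu(X)\ge2c$.
- Where $\rho\ge\rho_1$, the form $\nu$ is uniformly positive on the cones.
- A straightened passage is within $O(\rho_1)$ of an orbit segment of duration $z_0$. So it contributes at least $cz_0$, if $\rho_1$ was chosen small enough.

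Adding these contributions and using (8) completes the proof. ∎

We use Lemma 2.10 through the following observation. Let $\omega_s$ be a path of Hamiltonian structures tangent to $\mathcal K_{\delta_0}$. Suppose that $\operatorname{lk}(\dot\omega_s,\Gamma)\ge c''|\Gamma|$ for some $c''>0$ and all closed admissible $\Gamma$. Then *the path is increasing*. Indeed, by Lemma 2.9(1), any characteristic segment can be closed up by an admissible arc of bounded length. So a primitive of $\dot\omega_s$ has positive integral against every invariant probability measure of the characteristic flow, and we can average it.

**Step 3: Consequences of positive linking.**

**Proposition 2.11.** *Let $\sigma$ be an invariant measure on $R$ with $\operatorname{lk}(\sigma,\mu)>0$ for every invariant probability measure $\mu$ on $Y$.*

1. *Let $\tau$ be an invariant measure on $R$ with $\tau\ge a|\sigma|$ for some $a>0$ and $\operatorname{lk}(\tau,\tau)\ne0$. Then there are arbitrarily small $|s|$ and integral cycles $\Gamma$ in $Y\setminus R$ such that $\operatorname{lk}(\sigma,\Gamma)>0$ and $\operatorname{lk}(\tau+s\sigma,\Gamma)$ has the sign of $\operatorname{lk}(\tau,\tau)$.*
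2. *If $\sigma$ is positive, then every invariant probability measure on $R$ has nonzero linking number with some cycle in $Y\setminus R$.*

**Proof:** By Lemma 2.9(1), choose Hamiltonian structures $\beta^j$ tangent to $\mathcal K_{\delta_j}$. Scale them so that they have primitives tending to zero in $C^1$.

We begin with a remark on limits. Let $\Gamma_j$ be sums of closed curves that are admissible for $\delta_j$, with bounded total length. A subsequence converges uniformly to a finite sum $\Gamma$ of Lipschitz loops. Near $R$, a limit loop has a parametrization with $|\dot\gamma-X|\le C\rho(\gamma)$. If it met $R$, Gronwall's inequality would make it a closed orbit in $R$. So $\Gamma$ lies in $Y\setminus R$, and the linking numbers of $\Gamma_j$ with our approximations converge to those of $\Gamma$ with the measures.

(1) Reversing the orientation of $Y$ and the sign of $\sigma$ if necessary, assume $\operatorname{lk}(\tau,\tau)>0$. Take $\sigma_+$, $\sigma_-$ and $\tau_0=\tau-a|\sigma|$ as the given measures. For $|s|\le a$, the forms
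$$\omega^j_s=\tau_0^j+(a+s)\sigma_+^j+(a-s)\sigma_-^j+\beta^j$$
are Hamiltonian structures tangent to $\mathcal K_{\delta_j}$, and $\dot\omega^j_s=\sigma^j$. Take any $b\le a$ small enough that $\tau-b\sigma$ has positive self-linking. By Lemma 2.10 and the observation after it, there is an index $i$ such that $h(\omega^i_{-b})>0$ and such that, for all $j\ge i$, the three linear paths
$$\omega^i_{-b}\to\omega^j_{-b/2}\to\omega^j_{b/2}\to\omega^i_b$$
are increasing.

Apply Proposition 2.4 to the middle path, with the fixed structures $\omega_\pm=\omega^i_{\pm b}$. It gives $|s_j|\le b/2$ and orbit sets $\Gamma_j$ with
$$\operatorname{lk}(\sigma^j,\Gamma_j)\le B/b,\qquad\operatorname{lk}(\omega^j_{s_j},\Gamma_j)\ge1 .$$
By Lemma 2.10 the $\Gamma_j$ have bounded length. They are nonempty, so $\operatorname{lk}(\sigma^j,\Gamma_j)$ is also bounded below by a positive constant. Now pass to the limit.

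(2) Suppose that $\mu$ is an invariant probability measure on $R$ that links no cycle in $Y\setminus R$. Put $\omega^j_t=\sigma^j+t\mu^j+\beta^j$. By Lemma 2.10 there is $t_0>0$ such that, for $t\in[0,t_0]$ and large $j$, we have $\operatorname{lk}(\omega^j_t,\Gamma)\ge c'|\Gamma|/2$ for all closed admissible $\Gamma$. So these forms, and their positive combinations, are differentials of positive contact forms.

By Gray stability, Theorem 1.4 defines numbers $c_k(\omega)$ on this convex set of 2-forms. The set of finite sums of periods has measure zero [I]. Hence, by continuity, $c_k(\omega)$ does not depend on the choice of primitive or of Gray isotopy. By Theorem 1.4(2), $c_k$ is homogeneous of degree one and is nondecreasing along increasing paths.

Let $\varepsilon>0$. By Lemma 2.10, for large $i$ and all $j\ge i$, the linear paths from $(1-\varepsilon)\omega^i_t$ to $\omega^j_t$ and from $\omega^j_t$ to $(1+\varepsilon)\omega^i_t$ are increasing. Thus
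$$(1-\varepsilon)\,c_k(\omega^i_t)\le c_k(\omega^j_t)\le(1+\varepsilon)\,c_k(\omega^i_t).\tag{9}$$
Likewise, for a constant $C$ independent of $j$, the path $e^{Ct}\omega^j_t$ is increasing, and so is the reverse of $e^{-Ct}\omega^j_t$. So for fixed $k$, a subsequence of the functions $t\mapsto c_k(\omega^j_t)$ converges to a continuous function.

By Theorem 1.4(1), $c_k(\omega^j_t)=\operatorname{lk}(\omega^j_t,\Gamma_j)$ for an orbit set $\Gamma_j$, which has bounded length by (9). So each value of the limit function has the form $\operatorname{lk}(\sigma+t\mu,\Gamma)=\operatorname{lk}(\sigma,\Gamma)$, with $\Gamma$ an integral cycle in $Y\setminus R$. There are only countably many such numbers, so the limit function is constant. Then (9) gives
$$(1-\varepsilon)\,c_k(\omega^i_{t_0})\le(1+\varepsilon)\,c_k(\omega^i_0)\qquad\text{for every }k .$$
By Theorem 1.4(3), $(1-\varepsilon)^2h(\omega^i_{t_0})\le(1+\varepsilon)^2h(\omega^i_0)$. Letting $i\to\infty$ and then $\varepsilon\to0$, we get
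$$2t_0\operatorname{lk}(\sigma,\mu)+t_0^2\operatorname{lk}(\mu,\mu)\le0 .$$
Since $t_0$ can be taken arbitrarily small, this contradicts $\operatorname{lk}(\sigma,\mu)>0$. ∎

**Step 4: The topological argument.** Suppose that $X$ has no closed orbit and that Theorem 1.2 fails. The invariant probability measures form a compact convex set. By Lemma 2.2(1) and compactness, finitely many functions $\operatorname{lk}(\sigma_i,\cdot)$ have no common zero on it. Separating their joint image from the origin gives an invariant measure $\sigma$ with
$$\operatorname{lk}(\sigma,\mu)>0\quad\text{for every invariant probability measure }\mu .$$

If every point is chain recurrent, take $R=Y$. The self-linking of $2|\sigma|+s\sigma$ has positive derivative at $s=0$, so it is nonzero for some small $s$. Proposition 2.11(1) then gives a nonzero cycle in the empty set, which is absurd.

So some point is not chain recurrent. By Conley's theorem ([Co]; see [FKLZ] for the smooth version), there is a smooth function $\Lambda$ with $d\Lambda=0$ on the chain recurrent set and $d\Lambda(X)<0$ elsewhere. A component of a regular level of $\Lambda$ is transverse to $X$ and separates $Y$. It is a torus, because the Euler class of $TY/X$ is torsion. Call the closure of either side a *piece*. A piece has $b_1=1$ and $b_2=0$, and it is forward or backward invariant.

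Take a maximal chain of pieces contained in a fixed piece, and let $R$ be its intersection. A piece can always be shrunk by pushing its boundary inwards. So $R$ is compact and connected, and it has a neighborhood basis of pieces $A_1\supset A_2\supset\cdots$. Reversing time if necessary, we may assume that these are all forward invariant.

The function $\Lambda$ is constant on $R$. Otherwise a component of a regular level would meet $R$. It would be disjoint from the boundaries of all the pieces in the chain, and so it would bound a piece inside $R$, contrary to maximality. Since $R$ is forward invariant, $d\Lambda(X)=0$ on $R$. So $R$ consists of chain recurrent points. These never cross a regular level, so $R$ is invariant.

An invariant measure on $R$ has a class in $H_1(A_n;\mathbb R)\cong\mathbb R$. The kernels of these class maps decrease with $n$ and have codimension at most one. After discarding finitely many $A_n$, they are therefore all equal. Let $\zeta$ be a closed 1-form representing a generator of $H^1(A_1;\mathbb Z)$, and put $\Phi(\mu)=\int\zeta(X)\,d\mu$. A cycle in $Y\setminus R$ lies outside some $A_n$. Hence:

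$$\text{for a cycle }\Gamma\subset Y\setminus R,\text{ the functional }\operatorname{lk}(\cdot,\Gamma)\text{ on measures on }R\text{ is a multiple of }\Phi.\tag{10}$$

Let $\mathcal N$ be the set of invariant probability measures on $R$ with $\Phi=0$. We will use a simple compactness principle several times. A continuous function that is positive on the invariant probability measures of $R$ is also positive on those of $A_n$, for large $n$.

**Lemma 2.12.** *$\mathcal N$ is not empty.*

**Proof:** Otherwise we may assume that $\Phi>0$ on the invariant probability measures of some $A_n$. Averaging $\zeta$ gives a map $A_n\to S^1$ that increases along $X$. Let $S$ be a fiber over a regular value of both this map and its restriction to the boundary. The first return map $P:S\to S$ is defined everywhere and is continuous, and $A_n$ is homotopy equivalent to its mapping torus.

Since $b_0(A_n)=b_1(A_n)=1$ and $b_2(A_n)=0$, the Wang sequence shows that $1$ is an eigenvalue of $P_*$ on $H_0(S;\mathbb R)$, but not on $H_1$ or $H_2$. So the Lefschetz zeta function of $P$ has a pole at $1$, and some iterate of $P$ has nonzero Lefschetz number. This gives a closed orbit of $X$, a contradiction. ∎

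Call an invariant measure $\tau$ on $R$ *definite* if $\operatorname{lk}(\tau,\cdot)>0$ on $\mathcal N$. This is an open condition in the total variation norm. A measure in $\mathcal N$ is null-homologous in each $A_n$, so it does not link the restriction of $\sigma$ to $Y\setminus A_n$. Letting $n\to\infty$ shows that $\sigma|_R$ is definite. From now on $\sigma$ denotes $\sigma|_R$.

**Lemma 2.13.** *$\Phi$ does not vanish on all invariant measures on $R$.*

**Proof:** Suppose it does. Then $\operatorname{lk}(\sigma,\cdot)>0$ on the invariant probability measures of $U=A_n$, for $n$ large. Let $\nu$ be given by Lemma 2.2(3). By (10), its periods vanish.

The torus $\partial U$ sweeps out an open set $\partial U\times\mathbb R$ under the flow, disjoint from $R$. There $\nu=df$, and $Xf\ge2c$ inside $U$. So for large $t$, the level $\{f=t\}$ is a torus in the interior of $U$, obtained by flowing $\partial U$ forward. Choose $\rho_0$ smaller than its distance from $R$. The side of this torus containing $R$ is then a barrier for $M=\infty$. This contradicts Lemma 2.8. ∎

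**Lemma 2.14.** *Let $\tau$ be definite, with $\Phi(\tau)\ne0$. There is a rational homology sphere $Y'$ with a nowhere zero vector field, containing some $(A_n,X)$, in which $\tau$ links every invariant probability measure positively. For measures on $R$, the linking form $\operatorname{lk}'$ of $Y'$ differs from $\operatorname{lk}$ by a multiple of $\Phi\otimes\Phi$.*

**Proof:** Consider the compact convex set of pairs $(\Phi(\mu),\operatorname{lk}(\tau,\mu))$, where $\mu$ is an invariant probability measure on $R$. It misses the ray $\{0\}\times(-\infty,0]$ and meets $\{0\}\times(0,\infty)$. So there is an open interval of numbers $t$ for which $\operatorname{lk}(\tau,\cdot)+t\Phi$ is positive on these measures. After shrinking the interval, the same holds on $A_n$ for some large $n$.

Let $\lambda\subset\partial A_n$ be the longitude, that is, the slope that is rationally null-homologous in $A_n$. Since $\Phi(\tau)\neq0$, the form $\nu_\tau$ has a nonzero period on $\lambda$. The form $\zeta$ has period zero on $\lambda$, but its class on $\partial A_n$ is nonzero. So we can choose $t$ in our interval such that $\nu_\tau+t\zeta$ has period zero on a rational slope different from $\lambda$. Dehn filling along this slope gives a rational homology sphere $Y'$. Extend $X$ over the solid torus so that its core is a repelling closed orbit, and all other orbits there flow into $A_n$.

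For disjoint cycles in $A_n$, the difference $\operatorname{lk}'-\operatorname{lk}$ depends only on their homology classes. So it equals $\kappa\,\Phi\otimes\Phi$ for some $\kappa$. The same formula holds for measures. Indeed, over $A_n\times A_n$ the two Gauss forms differ by a multiple of $\zeta\times\zeta$, by forms pulled back from the factors, and by an exact form. The integral of the exact form over a product of two orbit segments of length $T$ is $O(T)$, so it does not contribute.

Evaluating on the filling slope gives $\kappa\Phi(\tau)=t$. So $\operatorname{lk}'(\tau,\cdot)$ is positive on the invariant probability measures of $A_n$. It is nonzero on $\lambda$, and hence on the core. Orient the core so that it is positive there too. ∎

By Lemma 2.13, a small perturbation makes $\Phi(\sigma)\ne0$ while keeping $\sigma$ definite. Rescale $\Phi$ so that $\Phi(\sigma)=1$. Apply Lemma 2.14 to $\sigma$. In $Y'$ the set $R$ is still chain recurrent and (10) still holds. So Proposition 2.11(1) applies in $Y'$. The cycle $\Gamma$ that it provides has $\operatorname{lk}'(\cdot,\Gamma)$ equal to a positive multiple of $\Phi$. Letting $s\to0$ there, and approximating $\tau$ by $\tau+a|\sigma|$, we obtain
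$$\operatorname{lk}'(\tau,\tau)\,\Phi(\tau)\ge0\qquad\text{for every positive invariant measure }\tau\text{ on }R.\tag{11}$$

Some positive invariant measure on $R$ has $\Phi\ne0$, and we may assume it has $\Phi>0$. To arrange this, reverse the orientations of $Y$ and $Y'$ and the signs of $\sigma$ and $\Phi$, if necessary. This preserves (11) and the definiteness of $\sigma$.

We claim that *some positive invariant measure on $R$ is definite*. Suppose not. The functions $\operatorname{lk}'(\tau,\cdot)$ on $\mathcal N$, for positive $\tau$, then form a convex cone that contains no positive function. By the Hahn–Banach theorem, some probability measure on $\mathcal N$ gives all of them a nonpositive integral. Its barycenter $\mu\in\mathcal N$ satisfies $\operatorname{lk}'(\tau,\mu)\le0$ for every positive $\tau$, including $\tau=\mu$.

Let $\tau$ be positive with $\Phi(\tau)>0$. Applying (11) to $\mu+\varepsilon\tau$ gives
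$$\operatorname{lk}'(\mu,\mu)+2\varepsilon\operatorname{lk}'(\tau,\mu)+\varepsilon^2\operatorname{lk}'(\tau,\tau)\ge0\qquad\text{for all }\varepsilon>0 .$$
The first two terms are nonpositive, so both vanish. Such measures $\tau$ span all invariant measures on $R$. Hence $\operatorname{lk}'(\sigma,\mu)=0$. But $\sigma$ is definite, and $\operatorname{lk}'=\operatorname{lk}$ when one argument lies in $\mathcal N$. This contradiction proves the claim.

Let $\tau$ be positive and definite. Adding a small positive measure, we may assume $\Phi(\tau)\ne0$. Apply Lemma 2.14 to $\tau$, and then apply Proposition 2.11(2) in the resulting manifold. It says that every invariant probability measure on $R$ links some cycle in the complement of $R$. By (10), the measures in $\mathcal N$ link no such cycle, and by Lemma 2.12 there are such measures. This contradiction proves Theorem 1.2. ∎
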